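# Large trees are graceful

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tree with $n$ edges is *graceful* if its vertices can be labelled bijectively by $0,\dots,n$ so that the differences along its edges are $1,\dots,n$. The graceful tree conjecture states that all trees are graceful. Letzter, Pokrovskiy and Williams showed that one can always obtain $(1-o(1))n$ distinct differences.

We remove the error term. For every $\delta>0$, we prove that every sufficiently large tree with at least $\delta n$ non-leaf vertices is graceful. A recent theorem on leaf extensions covers the remaining trees, so the conjecture holds for all sufficiently large trees.

## 1 Introduction

Many labelling and decomposition problems ask for a rainbow copy of a given graph in a particular edge-coloured complete graph. Probabilistic methods often give an almost spanning copy, and the difficulty is to use every vertex and every colour. This paper takes that last step for graceful labellings of trees.

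Let $T$ be a tree with $n$ edges. A bijection $\phi:V(T)\to\{0,\dots,n\}$ is *graceful* if the differences $|\phi(u)-\phi(v)|$, $uv\in E(T)$, are distinct. The notion is due to Rosa [13].

**Conjecture 1.1** (Graceful tree conjecture). *All trees are graceful.*

The conjecture implies Ringel's decomposition conjecture, which was proved for large trees by Montgomery, Pokrovskiy and Sudakov [11] and by Keevash and Staden [6]. Many special classes of trees are known to be graceful [3]. Adamaszek, Allen, Grosu and Hladký [1] showed that trees of maximum degree $o(n/\log n)$ can be labelled injectively with distinct differences if $o(n)$ extra labels are allowed.

The *gracesize* $\operatorname{gs}(T)$, defined by Erdős, Hell and Winkler [2], is the largest number of distinct differences given by a bijective labelling. Rosa and Širáň [14] proved that $\operatorname{gs}(T)\ge 5n/7$. The best general bound was the following.

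**Theorem 1.2** (Letzter, Pokrovskiy and Williams [7]). *Every tree with $n$ edges satisfies $\operatorname{gs}(T)\ge(1-o(1))n$.*

A recent preprint settles the case in which nearly all vertices are leaves.

**Theorem 1.3** ([8]). *Every tree obtained from a tree $H$ by attaching at least $10^{1500}|H|$ new leaves to the vertices of $H$, in any distribution, is graceful.*

Our main result treats all other large trees, with no restriction on degrees.

**Theorem 1.4.** *For every $\delta>0$ there is $n_0$ such that every tree with $n\ge n_0$ edges and at least $\delta n$ non-leaf vertices is graceful.*

**Corollary 1.5.** *Every sufficiently large tree is graceful. Equivalently, $\operatorname{gs}(T)=e(T)$ for all but finitely many trees.*

We quote Theorem 1.3 without reproving it, and use it only to deduce Corollary 1.5. We do not compute $n_0$, and the finitely many remaining cases of Conjecture 1.1 stay open.

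### 1.1 Reduction argument

We divide the trees according to their number of leaves.

**Lemma 1.6.** *For every $\delta>0$, every sufficiently large tree with $n$ edges, at least $\delta n$ leaves and at least $\delta n$ non-leaves is graceful.*

**Lemma 1.7.** *There is $\delta_0>0$ such that every tree with $n$ edges and at most $\delta_0n$ leaves is graceful.*

*Proof of Theorem 1.4 and Corollary 1.5.* For the theorem, use Lemma 1.7, or Lemma 1.6 with $\min(\delta,\delta_0)$. For the corollary, take $\delta=10^{-1501}$. If $T$ has fewer than $\delta n$ non-leaves, apply Theorem 1.3 to the tree $H$ that they induce. ∎

### 1.2 Rainbow reformulation

Give the edge $xy$ of the complete graph on $[0,n]$ the *colour* $|x-y|$. A graceful labelling is then a rainbow copy of $T$, which we build gradually.

A *partial embedding* is an injection $\phi:P\to[0,n]$, with $P\subseteq V(T)$, under which $T[P]$ is rainbow. Vertices of $P$ are *pinned* and the others are *free*. A *root* is a free vertex with a pinned neighbour. A *root edge* has one free end and an *inner edge* has two.

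There is a parity constraint. For $d\in\{1,2\}$, let $W_d$ be the set of vertices whose degree has the opposite parity to $d$. Under a bijective labelling, the sum of the colours is congruent to $\sum_v\deg(v)\phi(v)$ modulo $2$. It therefore has the parity of $1+\dots+n$ exactly when
$$\sum_{v\in W_d}\phi(v)\equiv(d+1)\binom{n+1}{2}\pmod 2.\tag{1.1}$$
A partial embedding is *$d$-consistent* if some vertex of $W_d$ is free or (1.1) holds.

## 2 Preliminaries

### 2.1 Organisation of the paper

Section 3 outlines the argument and Section 4 collects facts about trees. Section 5 shows that suitable partial embeddings extend to graceful labellings. Sections 6 and 7 construct such partial embeddings, proving Lemmas 1.6 and 1.7.

### 2.2 Notation

We write $[N]=\{1,\dots,N\}$. Intervals of labels or colours consist of integers. Constants in a hierarchy $a\ll b$ are chosen from right to left.

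A *branch vertex* has degree at least three. A path is *bare* if all its vertices have degree two in $T$, and a *segment* is a maximal bare path. A *leg* of a path is an edge with exactly one end on it. When $T$ is hung from a vertex, a path is *vertical* if it joins a vertex to a descendant.

Suppose that we wish to pin a vertex with $k$ pinned neighbours while avoiding $u$ given labels and colours. At most $(2k+1)u+k^2$ labels are unsuitable. To pin it *greedily* is to take any other label in a stated range. There will always be room to prescribe the parity of this label. We do so for the last vertex of $W_d$, so greedy pinning preserves consistency.

### 2.3 Probabilistic tools

We use the inequalities of Chernoff and McDiarmid [9], and the following two results. A *fractional matching* is a non-negative weighting of the edges of a hypergraph with weight at most $1$ at each vertex.

**Theorem 2.1** (Kahn [4]). *Let $\lambda\ll\gamma,1/r$. Suppose that a hypergraph with edges of size at most $r$ has a fractional matching of total weight $t$, in which the edges containing any two given vertices have weight at most $\lambda$. Then it has a matching with at least $(1-\gamma)t$ edges.*

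**Lemma 2.2** (Montgomery [10, Lemma 10.7]). *For large $s$ there is a bipartite graph of maximum degree at most $100$, with classes $A$ and $B\sqcup Z$, where $|A|=3s$ and $|B|=|Z|=2s$, which has a perfect matching between $A$ and $B\cup Z'$ for every $Z'\subseteq Z$ of size $s$.*

## 3 Proof strategy

If adjacent vertices receive labels close to $x$ and $N-x$, with $x$ uniform in $[0,N]$, then both labels and colours are uniformly distributed. This idea underlies [1] and [7]. From [7] we also take the splitting of the tree into bounded pieces, the placement of high-degree vertices near $0$, and an ordering trick used in Section 6.

An exact result meets two obstacles. The colour $n-j$ appears on only $j+1$ edges, so the largest colours cannot be handled randomly. Also, for trees that resemble paths, the distribution above leaves no room for corrections.

Section 5 assumes that both obstacles have been removed. The unused labels reach $N+g$ while the unused colours only reach $N$, and many free vertices are leaves or have two pinned neighbours. We then find an exact fractional embedding, round it, and finish with Montgomery's distributive absorption [10]. Related absorbers for rainbow trees appear in [11, 12].

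For trees with many leaves, it remains to use up the largest colours by explicit constructions. For trees with few leaves, we lay almost the whole tree along one rainbow path. Cutting this path frees colours. We reuse them on long edges, which free smaller colours, until all defects reach the centre of the label range.

## 4 Tree splitting

**Fact 4.1.**

1. *A tree with $\ell$ leaves has fewer than $\ell$ branch vertices, of total degree at most $3\ell$, and at most $2\ell$ segments.*
2. *A tree with $k$ non-leaves, of which $p$ are adjacent to leaves, has at least $k/L-4p$ disjoint bare paths on $L$ vertices.*
3. *Deleting at most $k/m$ suitable vertices from a $k$-vertex forest leaves components of order at most $m$.*

*Proof.* The first part follows from $\sum_v(\deg v-2)=-2$. For the second, delete the leaves. In the resulting tree, at most $2p$ vertices are branch vertices or were adjacent to leaves, and the others form at most $2p$ bare paths. For the third, repeatedly delete a lowest vertex whose subtree has more than $m$ vertices. ∎

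Call $P$ *tidy* if each component of $T-P$ sends at most two edges to $P$, and these have distinct free ends unless the component is a single vertex. A free vertex with two pinned neighbours is then called a *link*.

**Lemma 4.2.** *Let $P$ be tidy, and let $Q$ be a set of free vertices inducing $k$ components. There is a set $S$ of at most $4k$ vertices, each on a path between vertices of $P\cup Q$, such that $P\cup Q\cup S$ is tidy and has no new links.*

*Proof.* Take a component of $T-P$ containing $j\ge1$ components of $T[Q]$. Contract these, and add the edges to $P$. This gives at most $j+2$ terminals. In the minimal subtree containing them, put the at most $j$ non-terminal branch vertices into $S$. The subtree now falls into at most $2j+1$ paths. Add to $S$ the middle vertex of each such path with two edges. ∎

*Tidying* means pinning $S$ in an order in which each vertex has at most one earlier neighbour. If $k=1$, each vertex has at most three pinned neighbours when its turn comes.

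**Lemma 4.3.** *Let $K\ge3$. Hang a tree with $\ell$ leaves from any vertex, and let $m$ be the total degree of its vertices of degree at least $K$. There are at least $\ell/K^{K+4}-m-1$ disjoint vertical paths which avoid these vertices and contain exactly $K$ branch vertices each, including their ends.*

*Proof.* Take a maximal family, with $q$ paths. Join each branch vertex to its nearest branch ancestor. From this forest delete the vertices on the paths and those of degree at least $K$. At most $2+m+K^2q$ components remain, each of order at most $K^K$ by maximality. Hence $\ell\le2K^{K+1}(2+m+K^2q)\le K^{K+4}(1+m+q)$. ∎

A *$K$-spine* is either such a path or a single vertex of degree at least $K$. It has at least $K$ legs. By Lemma 4.3, when $\ell$ is large there are disjoint $K$-spines with $\Omega_K(\ell)$ legs in total, and one of them has $O_K(n/\ell)$ vertices.

## 5 Completing a rainbow embedding

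Fix a tidy partial embedding and $d\in\{1,2\}$. A *socket* consists of a free vertex of degree $d$, its *centre*, and its $d$ neighbours, the *anchors*, which must also be free.

An *instance* $(F,X,C)$ consists of a union $F$ of components of $T-P$, a set $X$ of $|F|$ unused labels, and a set $C$ of unused colours, one for each edge meeting $F$. The *full* instance has $F=T-P$. Given positive integers $N,g,w$, put
$$\|S\|=\sum_{x\in S}\frac1{g+\min(|x|,|N-x|)}.$$

**Definition 5.1.** An instance is *$(\delta,\alpha,\varepsilon)$-admissible* if $w\le\varepsilon g$, $g\le\varepsilon N$, and the following hold after translating all labels by a constant.

- **(A1)** We have $C\subseteq[N]$, $X\subseteq[0,(1+\varepsilon)N]$ and $[0,N+g]\setminus X=Y\cup Y'$, where $\|Y'\|\le\varepsilon$ and $\|[N]\setminus C\|\le\varepsilon$.
- **(A2)** For some $0\le h\le\sqrt\varepsilon$, every interval $I\subseteq[0,N+g]$ with $|I|\le3w$ satisfies $|Y\cap I|=h|I|\pm\varepsilon w$. If $Y\ne\emptyset$, then $F$ has at most $\sqrt\varepsilon N/\log(N/w)$ roots.
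- **(A3)** The roots in $F$ are divided into *good* and *bad* ones, and all links are good.
  - The pinned neighbours of a good root $v$ have labels within $w$ of an integer $b\notin(0,N)$, its *base*. Either $b\in\{0,N\}$, or $v$ has no free neighbour and $\|\{|x-b|:x\in Y'\}\cap[N]\|\le\varepsilon$.
  - The distances $\operatorname{dep}(v)$ from the bases to $[0,N]$ are at most $\varepsilon N/\alpha$ and sum to at most $\varepsilon N^2$.
  - The bad roots have total degree at most $\varepsilon N$, and their pinned neighbours have labels in $[-\varepsilon N,(1+\varepsilon)N]$.
- **(A4)** At least $\alpha N$ vertices of $F$ are leaves of $T$ or links. There are at least $\delta N$ disjoint sockets in $F$ whose anchors are non-roots or, if $d=1$, good roots.

**Lemma 5.2.** *Let $\alpha\le\delta$, $\varepsilon/\alpha\ll\delta$ and $1/N\ll\lambda\ll\eta,\varepsilon,1/D$. Let $\phi$ be a tidy $d$-consistent partial embedding whose full instance is $(\delta,\alpha,\varepsilon)$-admissible with $w\ge\eta N$. Suppose that free vertices have degree at most $D$ and neighbours of links have degree two. Suppose also that each number is the difference between the labels of the two neighbours for at most $\lambda N$ links. Then $\phi$ extends to a graceful labelling.*

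We keep these parameters throughout the section and use only the sockets from (A4). For $v\in F$, let $X_v$ be the set of labels in $X\cap(w,N-w)$ which give every root edge at $v$ a colour in $C$. Put $\operatorname{dep}(v)=0$ unless $v$ is a good root. If $v$ has a free neighbour and is not a bad root, then
$$\|[-w,N+w]\setminus(X_v\cup Y)\|=O(\varepsilon).\tag{5.1}$$

**Observation 5.3.** *Let $u$ be an anchor, $c\in[N]$ and $r=\min(N/10,\,N+g-c)$. At least $r/2$ labels $x\le N/10$ satisfy $x\in X_u$ and $x+c\in X$.*

Indeed, a set of norm $O(\varepsilon)$ has $O(\varepsilon r)$ elements in $[0,r]\cup[c,c+r]$, and $Y$ has $O(\sqrt\varepsilon\,r)$ elements there.

### 5.1 Finding a fractional embedding

**Lemma 5.4.** *An admissible instance has label distributions $\mu_v$, for $v\in F$, and couplings $\nu_{uv}$ of $\mu_u$ and $\mu_v$, for the inner edges $uv$, under which the expected number of uses of each label in $X$ and each colour in $C$ is exactly $1$. All non-zero values of $\mu_v$ are $\Theta_\delta(1/N)$, and all values of $\nu_{uv}$ are $O_{\delta,\eta}(1/N^2)$.*

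*Proof.* We call the expected number of uses the *load*. Choose $\varepsilon/\alpha\ll\sigma\ll\delta$ and put $\beta=\sigma^2\alpha\ge\varepsilon$. Implied constants depend only on $\delta$. We have $|F|=(1-h+O(\varepsilon))N$ and $|C|=(1-O(\varepsilon))N$. There are at least $\delta N$ non-roots and $\delta N$ inner edges.

**Step 1: a continuous model.** At most $\delta N/5$ vertices of $F$ have degree above $10/\delta$. We give signs $s_v$ to some of the others. Let $k=\lfloor\alpha N/20\rfloor$.

- If $2k$ of them are good roots, take $k$ with bases on the same side. Give them sign $1$ if the bases are at most $0$, and $-1$ otherwise. Give the opposite sign to $k$ socket centres, and let $\psi(x)=x(1-x)$.
- Otherwise (A4) provides $k$ leaves and $k$ anchors which are not roots. Give them signs $-1$ and $1$ respectively, and let $\psi(x)=(2x-1)(1-|2x-1|)$.

All other signs are $0$. Put $Z_v=U_v+\sigma s_v\psi(U_v)$, with $U_v$ uniform in $[0,1]$. To an inner edge $e=uv$ assign $|Z_u-Z_v|$, where $U_v=1-U_u$. To a root edge $e$ at a good root $v$ assign $Z_v$ or $1-Z_v$, according as the base is at most $0$ or at least $N$.

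By a change of variables, this quantity has density
$$1+\sigma s_e(2x-1)+O(\sigma^2),$$
with no error if no end of $e$ has a non-zero sign. In the first case $s_e=1$ for root edges at signed roots and $s_e=0$ otherwise, since for an inner edge the first-order change in the density of $Z_u-Z_v$ is odd. In the second case $s_{uv}=s_u+s_v$ for inner edges, and $s_e=0$ for root edges. Either way, $S:=\sigma\sum_es_e/N=\Theta(\sigma\alpha)$.

Put $\theta=(1-\sqrt\sigma)SN/e(F)=\Theta(\sigma\alpha)$. On each inner edge, now make $U_u,U_v$ independent with probability $\theta$. The distance between two independent uniform variables has density $2(1-x)$. So the densities, summed over all edges not meeting bad roots and divided by $N$, give
$$1+\sqrt\sigma\,S(2x-1)+O(\beta).\tag{5.2}$$

**Step 2: the label distributions.** Let $\xi_v$ be $\lfloor NZ_v\rfloor$ plus an independent uniform integer in $[-w,w]$, and let $p_v$ be its law. For $x\in(w,N-w)$,
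$$Np_v(x)=1-\sigma s_v\psi'(x/N)+O(\sigma^2|s_v|+\varepsilon).$$
Also $\mathbb P(\xi_v\in X_v)=1-h+O(\varepsilon+\operatorname{dep}(v)/N)$. Since $\sum s_v=0$, the laws $p_v(\,\cdot\mid X_v)$ give each label load at most $1+O(\beta)$.

Use these laws as $\mu_v$ for the roots. For the non-roots, multiply them by $1-B\beta$, where $B=O(1)$ is large enough to make all label loads at most $1$. Then share the unused capacity of each label of $X$ equally among the non-roots. Since $|X|=|F|$, this gives probability distributions. They have the required label loads and bounds, and those of non-roots have support $X$.

**Step 3: partial couplings.** For an inner edge $e=uv$, let $p_e$ be the law of $(\xi_u,\xi_v)$ when $U_v=1-U_u$. Let $\Omega_e$ be the set of pairs in $\operatorname{supp}\mu_u\times\operatorname{supp}\mu_v$ with colour in $C$. For a large $B'=O(1)$, let $\nu_e^0$ be the restriction to $\Omega_e$ of
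$$(1-\theta)\frac{1-B'\beta}{(1-h)^2}\,p_e\mathbf 1_{X_u\times X_v}+\theta\,\mu_u\otimes\mu_v.$$
Given $U_v$, the probability that $\xi_v\in X_v$ is at most $1-h+\varepsilon$. Hence the marginals of $\nu^0_e$ are at most $\mu_u$ and $\mu_v$. Its mass is $1-O(\beta)$, and it gives each colour mass $O(1/N)$.

For $f:C\to\mathbb R_{\ge0}$, put $\|f\|_*=\sum_c f(c)/(N+g-c)$. We claim that the load of $c\in C$, including root edges, is at least (5.2) at $x=c/N$ minus $f(c)$, where $\|f\|_*=O(\varepsilon)$. The added noise changes (5.2) by $O(\beta)$, except within $3w$ of $0$ and $N$, and these colours contribute $O(w/g)$ to $\|f\|_*$. The other losses are as follows.

- *Inner edges and $Y$.* Given $U_u,U_v$ and a sign, the possible pairs $(x,x\pm c)$ form an interval of at most $2w+1$ equally likely pairs. This interval is non-empty with probability $O(w/N)$. By (A2), forbidding $Y$ leaves at least $1-2h$ times the probability of $c$, minus $O(\varepsilon/N)$. The factor $(1-h)^{-2}$ compensates, since $h^2\le\varepsilon$. The same factor is present in $\mu_u\otimes\mu_v$.
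- *Inner edges and other labels.* The event $\xi_v=x$ has probability $O(1/N)$. On it, any colour $c\le N$ satisfies $N+g-c=\Omega(g+\min(|x|,|N-x|))$. By (5.1), the total contribution to $\|f\|_*$ is $O(\varepsilon)$.
- *Root edges at good roots.* The shifts by $\operatorname{dep}(v)$ change (5.2) by $O(\varepsilon)$. An edge at $v$ misses the colours up to $\operatorname{dep}(v)+2w$, a set of norm $O(\varepsilon)$ by (A1) and (A3), and a translate or reflection of $Y$. It thus contributes $O(\varepsilon+\operatorname{dep}(v)/N)/N$ to $\|f\|_*$, plus $O(\sqrt\varepsilon\log(N/w))/N$ if $Y\neq\emptyset$. These terms sum to $O(\varepsilon)$.

This proves the claim. Let $\Delta(c)\ge0$ be the amount by which the load of $c\in C$ falls short of $1$. Since (5.2) exceeds $1$ for $x\ge3/4$,
$$\|\Delta\|_*=O(\sqrt\sigma\,\theta).\tag{5.3}$$
The total load is at most $|C|$, so the total excess above $1$ is $O(\sqrt\sigma\theta N)$.

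There are at most $(1-\delta)N$ root edges, and at a good root distinct labels give distinct colours. Hence root edges give each colour load at most $1-\delta/2$. Remove each excess by scaling down proportionally the masses of the $\nu_e^0$ on that colour. The resulting measures $\nu_e^1$ have mass $1-O(\sqrt\sigma\theta)$ and are still $\Omega(\theta/N^2)$ everywhere on $\Omega_e$.

**Step 4: correcting the colours.** Let $C_0=C\cap[1,0.7N]$, and let $\pi$ spread mass $1/2$ uniformly over each parity class of $C_0$. For each $e$ and $(x,y)\in\Omega_e$ we construct a signed measure $\tau_{xy}$ on $\Omega_e$ with marginals $\mathbf 1_x,\mathbf 1_y$ and colour distribution $\pi$. It will be the sum of a non-negative measure with values $O(1/N)$ on row $x$ and column $y$, and a signed measure with values $O(1/N^2)$.

Choose parities for $x',y'$ uniformly. Then choose $x',y'\in[0.4N,0.6N]$ with these parities, uniformly subject to $(x,y'),(x',y),(x',y')\in\Omega_e$. There are $\Omega(N^2)$ choices. Average
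$$\mathbf 1_{(x,y')}+\mathbf 1_{(x',y)}-\mathbf 1_{(x',y')}.$$
The result has the required marginals. Its signed colour distribution $\rho$ is supported on $C_0$, has values $O(1/N)$, and has mass $1/2$ on each parity.

To turn $\rho$ into $\pi$, move mass $2\rho(c_1)\pi(c_2)$ from $c_1$ to $c_2$ whenever $c_1\equiv c_2\pmod2$. Route it through a uniform $c_3\in C_0$ with $|c_1-c_3|/2,\,|c_2-c_3|/2\in C$. Each ordered pair $(c,c')$ then carries mass $O(1/N^2)$. A move from $c$ to $c'$ is made by
$$\mathbf 1_{(z,z+c')}-\mathbf 1_{(z,z+c)}+\mathbf 1_{(z',z+c)}-\mathbf 1_{(z',z+c')},\qquad z'=z+\tfrac12(c+c'),$$
averaged over the $\Omega(N)$ values $z\in[0.1N,0.2N]$ for which all four pairs lie in $\Omega_e$. This has zero marginals, and its last two pairs have the same colour. Each pair arises from $O(N)$ triples $(c,c',z)$, so the total change in any value is $O(1/N^2)$. This constructs $\tau_{xy}$.

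Let $\kappa_e$ be any coupling of the parts of $\mu_u,\mu_v$ missed by $\nu_e^1$. Take one edge from each socket and divide $\Delta(c)$ equally among these edges. On each of them, spread its share uniformly over the pairs $(x,x+c)$ from Observation 5.3. Let $\chi_e$ be the resulting measure, with $\chi_e=0$ on other edges. By (5.3), its marginals have values $O(\sqrt\sigma\theta/N)$. Define
$$\nu_e=\nu_e^1+\chi_e+\sum_{x,y}(\kappa_e-\chi_e)(x,y)\,\tau_{xy}.$$
Here the sum is over $\operatorname{supp}\mu_u\times\operatorname{supp}\mu_v$. This is legitimate because the construction of $\tau_{xy}$ did not use $|x-y|\in C$.

The marginals of $\nu_e$ are correct. Each colour of $C$ has load $1$, because $\sum_e\kappa_e$ and $\sum_e\chi_e$ have equal mass. The negative contributions are $O(\sqrt\sigma\theta/N^2)$ at each point of $\Omega_e$, so $\nu_e\ge0$. Finally, $\nu_e=O(1/(Nw))$. ∎

### 5.2 Using hypergraph matchings

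A pinned vertex of large degree ties labels to colours, which creates large codegrees. We remove these with a preliminary random matching. Kahn and Kayll [5] treat this phenomenon more generally.

**Lemma 5.5.** *Let $1/N\ll\lambda\ll\gamma,1/m,\eta,\varepsilon$. Suppose that an admissible instance has components of order at most $m$, and that its links satisfy the conditions of Lemma 5.2. Then the partial embedding extends, using $X$ and $C$, to all but $\gamma N$ of these components.*

*Proof.* Implied constants depend on $\delta,\eta,m$, and it suffices to lose $O(\gamma N)$ components. By the pigeonhole principle, choose $\lambda\ll\lambda_1\ll\lambda_2\ll\gamma,1/m,\eta,\varepsilon$ so that the pinned vertices meeting between $\lambda_1N$ and $\lambda_2N$ root edges meet at most $\gamma N$ in total. Ignore the components adjacent to them. Call a pinned vertex *heavy* if it meets more than $\lambda_2N$ root edges.

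Label each component by the tree-indexed Markov chain with the couplings of Lemma 5.4. Each labelling of a $j$-vertex component has probability $O(N^{-j})$. Form a hypergraph on the components, labels and colours. Each injective rainbow labelling gives an edge, consisting of the component and the labels and colours it uses, weighted by its probability. This is a fractional matching whose weight is the number of components minus $O(1)$.

Split each edge into *atoms*. For each root adjacent to a heavy vertex, its label and the colour of its root edge form one atom. All other atoms are singletons. The edges containing two given vertices in different atoms have weight $O(\lambda_1)$. Indeed, a component uses a given label or colour with probability $O(1/N)$. It uses two given ones with probability $O(1/N^2)$, unless both are determined by the label of one root. Outside a single atom, that is possible for only $O(\lambda_1N)$ roots.

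The two-element atoms form a bipartite graph $\Gamma$ of maximum degree at most $2/\lambda_2$. Its edges have the form $\{x,|x-p|\}$, where $p$ is one of at most $1/\lambda_2$ labels. So its balls of radius $r$ have at most $4(2r+1)^{1/\lambda_2}$ vertices. We may therefore repeatedly remove a ball of bounded radius which grows by a factor of at most $1+\gamma\lambda_2$ in the next step. This partitions the vertices into blocks of size at most $b=b(\gamma,\lambda_2)$ and cuts $O(\gamma N)$ edges of $\Gamma$.

Delete the hyperedges containing a cut atom, two atoms in one block, or an atom of load less than $\xi=\gamma\lambda_2$. The lost weight is $O(\gamma N)$.

Independently in each block, choose a random matching of $\Gamma$ containing each pair with probability equal to its original load. This is possible because $\Gamma$ is bipartite. A pair *survives* if it is chosen, and a singleton survives if it is uncovered. The survival probability $q(a)$ of an atom is at least its original load. Keep the hyperedges all of whose atoms survive, and divide their weights by $\prod q(a)$. This preserves the expected total weight.

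Conditional on an atom surviving, its new load has mean at most $1$. Two terms of this load are independent unless their hyperedges meet a further common block, so its variance is at most $b\lambda_1\xi^{-O(1)}$. By Chebyshev's inequality, deleting the hyperedges through atoms of load above $1+\gamma$ loses expected weight $O(\gamma N)$. The surviving atoms are disjoint, and pairs of them have weight at most $\lambda_1\xi^{-O(1)}$. Fix an outcome with at least the expected weight, divide by $1+\gamma$, and apply Theorem 2.1 with the atoms as vertices. ∎

### 5.3 Absorbing the remainder

*Proof of Lemma 5.2.* Choose $\lambda\ll\gamma\ll\rho\ll\beta\ll1/m\ll\eta,\varepsilon,1/D$. By Fact 4.1, we can make all free components have order at most $m$ by pinning at most $N/m$ vertices. Pin them greedily in $[0.4N,0.6N]$, tidying after each. Declare new roots bad and discard the affected sockets. If $W_d$ still has a free vertex, fix one, $v^*$.

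To *install* a socket, pin its anchors at prescribed labels, and then greedily pin the rest of its component except the centre. Each vertex has at most two pinned neighbours at its turn. We always use a new component, not containing $v^*$.

An *element* is a label or colour that was unused at the start of the proof. There are four *classes*: even labels, odd labels, even colours and odd colours. Before Lemma 5.5 is applied, we will use or reserve $O(N/m+m\beta N)\le\varepsilon w$ elements. All greedy choices avoid reserved elements.

A *selector* for $a_1,\dots,a_j$ is a set of installed sockets with some reserved *private* elements, such that, for each $i$, the centres can be labelled using exactly the private elements and $a_i$. When $j=2$ we call it a *switch*.

**Claim 5.6.** *Any $j\le100$ elements of one class have a selector with $O(1)$ sockets and new private elements.*

*Proof of claim.* A socket whose anchors are placed symmetrically about $(x+y)/2$ uses the same colours whether its centre has label $x$ or $y$. Given labels $a,b$ of the same parity, choose $y,y'\in[0.4N,0.6N]$ of that parity. Install such sockets for $(a,y)$, $(y,y')$ and $(y',b)$. If $d=2$, choose the three distances from anchors to midpoints independently in $[1,N/10]$. The required labels are distinct non-constant affine functions of these parameters. The required colours, including those of root edges at anchors, are absolute values of non-constant affine functions, no two of which agree up to sign. Only $O(\sqrt\varepsilon N)$ values are unavailable, so most choices work. With $y,y'$ and the colours at the centres private, this is a switch.

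Given colours $c_1,c_2$ of the same parity, take two sockets. By Observation 5.3, choose first anchors $x_1,x_2\le N/10$ so that the labels $x_i,x_i+c_i$ and any root edge colours are available and distinct, and $2x_1+c_1\ne2x_2+c_2$. Choose $c\in[0.4N,0.5N]$ of the same parity as $c_1$. Socket $i$ has the two positions $x_i+c_i$ and $x_i+c$. If $d=2$, put its second anchor midway between them. Most $c$ make all required elements available and distinct. Add a label switch between the two positions of each socket. The first edges of the sockets can use $(c_1,c)$ or $(c,c_2)$, with everything else unchanged. This is a switch.

In general, take one socket and $j$ placements of its centre, of equal parity and with disjoint elements. Each placement has $d+1$ coordinates: a label and $d$ colours. Choose the parity so that one coordinate lies in the class of the $a_i$. Join that coordinate of placement $i$ to $a_i$ by a switch. For each other coordinate, take a new element of its class and join it by switches to all $j$ values of the coordinate. Make everything except the $a_i$ private. Using placement $i$ now selects $a_i$. ∎

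**The reservoir.** Reserve each unused element independently with probability $\beta$, obtaining a set $R$. By McDiarmid's inequality, we may assume that each class has $\Theta(\beta N)$ elements in $R$ and that the following hold.

- **(R1)** Given at most two distinct labels in $[-N/100,1.01N]$, there are $\Omega(\beta^3N)$ labels in $R$, of either parity, whose differences with them are distinct colours in $R$.
- **(R2)** For each unused element $a$ and each socket, a fraction $\Omega(\beta^2\eta)$ of the tuples in $[0,N]^d$ are legal anchor labels which use nothing from $R$ and allow a placement of the centre using $a$ and otherwise only $R$.

For (R1), and for (R2) when $a$ is a label, consider labels in $[0.4N,0.6N]$. When $a$ is a colour, use Observation 5.3 for the first anchor.

Let $k=\lfloor\rho N\rfloor$. Take $2k$ *covering sockets* and give each an independent uniform tuple in $[0,N]^d$. The expected number of pairs of tuples sharing a label, a root edge colour or a difference between anchors is $O(\rho k)$. Install the sockets whose tuples are legal, avoid $R$ and lie in no such pair. Install the others greedily. By the Chernoff and Markov inequalities, we may assume that each parity pattern of anchors occurs $\Omega(k)$ times, and that each $a$ has $\Omega(\beta^2\eta k)$ placements as in (R2) on distinct sockets. Each element of $R$ occurs in $O(1)$ of the placements for $a$.

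Give each label class the *quota* $k$ and each colour class the quota $dk$. For each class, let $R'$ be its part of $R$ and apply Lemma 2.2 with $s$ equal to $|R'|$ minus the quota. Identify $R'$ with a subset of $Z$ and delete the rest of $Z$. Identify $B$ with newly reserved elements of the class. Build a selector for the neighbourhood of each vertex of $A$. If exactly the quota is later used from $R'$, these selectors can use precisely the rest of $R'$, the set $B$ and their private elements.

**Finishing.** The untouched components and the unreserved unused elements form an instance, since the selectors and covering sockets need exactly as many labels and colours as are reserved. It is $(\delta/2,\alpha/2,2\varepsilon)$-admissible. Apply Lemma 5.5, and unpin the component of $v^*$ if it was embedded.

Embed the $O(m\gamma N)$ remaining vertices of this instance using (R1), making sure that (1.1) holds. Use up the $O(m\gamma N)$ remaining unreserved elements with covering sockets.

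The other covering sockets will be filled using (R1), and we may choose the parities of their labels. In total, $2k$ labels and $2dk$ colours will have been taken from $R$. First assign odd labels to half of the sockets of each pattern. The numbers of odd labels and odd colours taken then differ from $k$ and $dk$ by $O(m\gamma N)$. Changing a label from even to odd changes these numbers by $(1,j)$, where $j\in\{-d,-d+2,\dots,d\}$ depends on the pattern. So we can take exactly $k$ odd labels, and either $dk$ or $dk+1$ odd colours.

In the second case, fill the label selectors by Lemma 2.2 and the colour selectors arbitrarily. This gives a bijective labelling with one odd edge more than there are odd numbers in $[n]$, contrary to (1.1). So all quotas are met, and the selectors complete a graceful labelling. ∎

## 6 Proof of Lemma 1.6

Choose
$$1/n\ll1/D\ll\eta_3\ll\eta_2\ll\eta_1\ll1/K\ll\varepsilon\ll\delta.$$
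If at least $\delta n/50$ vertices are adjacent to leaves, let $d=1$. Otherwise let $d=2$, and note that Fact 4.1 gives $\delta n/10$ disjoint bare paths on five vertices.

In each of three cases we build a tidy $d$-consistent partial embedding with no links, at most $\varepsilon n$ pinned vertices, and free degrees at most $D$. It will have $n\le(1+\varepsilon)N$, $g=\Omega(n)$, $w=\lfloor\varepsilon g\rfloor$ and $Y=\emptyset$. Once (A1) and (A3) are checked, the full instance is $(\delta/100,\delta/100,\varepsilon)$-admissible and Lemma 5.2 applies.

Call the label $a$ the *left position* $a$, and the label $n-b$ the *right position* $b$. An edge between them has *index* $a+b$ and colour $n-a-b$. A vertex is *huge* if its degree exceeds $\eta_2n$.

### Case 1: some vertex $v$ has at least $\eta_1\eta_2n$ non-leaf neighbours

Put $t=\lfloor\eta_3n\rfloor$ and $g=\lfloor\varepsilon t/100\rfloor$. Choose non-leaf neighbours $u_0,\dots,u_{t-1}$ in components of $T-v$ of order at most $2/(\eta_1\eta_2)$. Avoid the component of one vertex of $W_d\setminus\{v\}$, if there is one. If there is none, then $d=1$ and (1.1) will hold.

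Pin $v$ at $0$ and $u_j$ at $n-j$. For $j<g$, pin another neighbour of $u_j$ at $t+g-1-2j$. This uses exactly the colours above $N=n-t-g$. Pin the other vertices of degree above $D$ greedily in $[1,w]$, tidying in the same range.

The norms in (A1) are at most $g/(t-g)+O(n/(Dg))\le\varepsilon$. Roots outside the $t$ chosen components are good with base $0$. The others have total degree at most $4t/(\eta_1\eta_2)\le\varepsilon N$.

### Case 2: Case 1 fails, and the vertices of degree in $[K,\eta_2n]$ have total degree at least $\eta_1n$

Let $Z$ be the set of vertices of degree at least $K$. A neighbour of $v\in Z$ is *pendant* if its component in $T-v$ avoids $Z$. Considering the minimal subtree containing $Z$, we see that the vertices of $Z$ have at most $2|Z|$ non-pendant neighbours in total. So at least half of the degree in the case hypothesis is carried by non-huge vertices $v\in Z$ with at most $8\deg(v)/K$ non-pendant neighbours.

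Put $\rho=\eta_1/100$. From those vertices, within one class of the bipartition of $T$, choose disjoint sets $Z_1\ni v_1$ and $Z_2\ni v_2$, each of total degree between $\rho n$ and $2\rho n$. By choosing $v_1$ first, we may fix a path $v_1uu'$ with $u,u'\notin Z_1\cup Z_2$. If $|W_d|\le4$, take $v_1,v_2\notin W_d$.

For some $s\in\{1,2\}$, pin $v_1,u'$ at left positions $0,s$, and $u,v_2$ at right positions $0,s$. This is $d$-consistent unless $W_d\subseteq\{u,u'\}$. In that event, if $u'\in W_d$, choose $s$ to satisfy (1.1). If $W_d\subseteq\{u\}$, then $d=1$ and (1.1) holds, because $n$ is even when $W_1=\{u\}$.

Tidy. Then pin the following vertices one at a time, tidying after each:

1. the members of $Z_1$ and $Z_2$, alternately;
2. the non-pendant neighbours of $Z_2$ and the non-leaf neighbours of $u$;
3. the vertices of degree above $D$.

Throughout, members of $Z_2$ go to right positions in $\bigcup_{i\text{ odd}}(100^i,100^{i+1}/2]$. All other vertices go to left positions in $\bigcup_{i\text{ even}}(100^i,100^{i+1}/2]$. Greedily, the $j$th vertex receives a position $O(j)$. There are $O(\rho n/K)$ of these vertices. Every $v\in Z_1\cup Z_2$ retains at least $\deg(v)/2$ pendant neighbours in entirely free components, even after we protect one free vertex of $W_d$.

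Next we use up the indices in stages, by pinning these neighbours. Stage $0$ uses edges at $v_1$ for the unused indices in $[1,100]$. Stage $i\ge1$ treats the unused indices in $(100^i,100^{i+1}]$. It uses edges at vertices of position at most $100^i/2$, from $Z_1$ for even $i$ and from $Z_2$ for odd $i$. These vertices include $v_1$ or $v_2$, and they either number $\Omega(100^i)$ or form the whole set. Since $K$ is large, they have enough edges.

As in [7], assign increasing indices to the edges in non-increasing order of the position of their pinned ends. The new positions then strictly increase. They lie in $(100^i/2,100^{i+1}]$ on the opposite side, which has not been used.

Let $t_0=100^i$, with $i$ even, be the first such number that is at least twice every position used before the stages. Then $t_0=O(\rho n/K)$. Let stage $i$ continue up to the index $t=\lfloor\rho n/4\rfloor$. Put $g=\lfloor\varepsilon t/100\rfloor$, and run a last stage for $(t,t+g]$ using $Z_2$.

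Put $N=n-t-g-1$. The used labels in $[0,N+g]$ lie in $[0,t_0]$, except for $g$ labels in $(t-t_0,t+g]$. The used colours in $[N]$ are at most $t_0$. This gives (A1).

Roots adjacent to labels in $[0,t_0]$ are good with base $0$, as $t_0\le w$. Leaves adjacent to $u$ are good with base $n$. Every other root has degree below $K$, and is adjacent to $Z_2$ or to a vertex pinned in the stages. Their total degree is $O(K^2\rho n)\le\varepsilon N$.

### Case 3: Cases 1 and 2 fail

Delete the leaves at huge vertices to obtain $T'$. The vertices of degree at least $K$ in $T$ have total degree at most $3\eta_1n$ in $T'$. Let $J=\lfloor\eta_3n\rfloor$. We choose paths $P_1,\dots,P_J$ of a common order $L\in[K,1/\eta_1]$, and some *usable* legs.

**(a)** Suppose that $T'$ has at least $\delta n/(10K)$ leaves. Lemma 4.3 gives $\Omega_{K,\delta}(n)$ paths with $K$ branch vertices. Discard the $O(K^5\eta_1n)$ paths within distance five of a vertex of degree at least $K$, or of one fixed vertex of $W_d$ if there is one. Each remaining path is within distance four of $O_K(1)$ others. By the pigeonhole principle, we find $J$ of equal order at pairwise distance at least five. Orient each so that at least $K/2$ branch vertices lie in its first half. One leg at each of these vertices is usable.

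**(b)** Otherwise there is a huge vertex, and Fact 4.1 gives $\delta n/(3K)$ disjoint bare paths of order $K+4$. Let $L=K$. Walk from a huge vertex to the far end of one of these paths. Let $v$ be the last huge vertex on the walk, and let $P_1$ consist of the $K$ vertices starting at $v$. Let $P_2,\dots,P_J$ be the middles of bare paths disjoint from $P_1$. The edges from $v$ to leaves are usable. Both $W_1$ and $W_2$ will keep free vertices.

We lay the paths in a zigzag, as in Rosa's labelling of caterpillars [13]. Pin the first vertex of $P_1$ at $0$, and set a left pointer $a=0$ and a right pointer $b=-1$. The remaining vertices of $P_1,\dots,P_J$ go to alternating sides. To place one, advance the pointer on its side one step at a time until it reaches an unused position, and pin the vertex there.

Each step increases $a+b$ by one. The new index is used by a path edge unless the position was occupied or the vertex starts a path. In these cases the index is *missed*. If this happens while $P_j$ is being laid, cover the index at once by pinning the free end of a usable leg of some $P_i$ with $i\le j/2$.

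The pinned end of such a leg is at least $jL/10$ behind its pointer. So the other end lands at least $jL/10$ ahead of the other pointer, and causes one further miss when it is reached. Thus the misses form chains, one for each path after the first. At most $j$ positions ahead of the pointers are occupied.

While there have been at most $jL$ misses, the index is at most $2jL$, and successive indices in a chain grow by a factor of at least $1.05$. By induction, the number of misses during the first $j$ paths is at most
$$\sum_{i\le j}\bigl(1+\log_{1.05}(6j/i)\bigr)\le100j.$$
In (a), more than $j$ usable legs remain and they lead to distinct labels, so one label is unused. In (b), the right position taken equals the index, so it is unused.

At the end, cover the next $g=\lfloor\sqrt K\rfloor J$ indices in the same way, using legs of the first $J/2$ paths. Translate the labels by $-a$ and put $N=n-a-b-g-1$. The used labels in $[0,N+g]$ have norm at most $(J+1)/g+10g/(JL)=O(K^{-1/2})$.

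Pin the other huge vertices in order of distance from $P_1$. Each has at most one pinned neighbour. Place it within $w$ of $0$ or $N$, whichever is nearer to that neighbour. Next apply Lemma 4.2 with $P=\emptyset$ to the whole pinned set. It adds $O(J)$ vertices, each with at most $2+2/\eta_2$ pinned neighbours. Pin these greedily in $[0.4N,0.6N]$. Do the same for the vertices of degree above $D$, tidying after each. These steps use $O(J)$ labels and colours, so (A1) holds.

Leaves at huge vertices are good. For leaves at $v$ in (b), take the label of $v$ as base; all but $O(J)$ labels of $Y'$ are at distance more than $N$ from it. The other roots number at most $3\eta_1n+O(KJL)$ and have total degree $O(K\eta_1n)\le\varepsilon N$. This proves Lemma 1.6. ∎

## 7 Proof of Lemma 1.7

Suppose that the lemma is false. Then there is a sequence of non-graceful trees with $n$ edges and $\ell$ leaves such that $\Lambda=n/\ell\to\infty$. We may assume that $\ell$ is constant or $\ell\to\infty$. Asymptotic notation refers to this sequence.

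Choose an even $m$ such that $N_0=n-2m=\ell\Lambda^{0.4}+O(1)$. Labels in $[m,n-m]$ are *central*, and colours in $[N_0]$ are *small*. The *radius* of a label $x$ is $|x-n/2|$, and that of a colour $c$ is $c/2$. A segment is *long* if it has at least $\Lambda^{0.25}$ vertices. Only $O(\ell\Lambda^{0.25})$ vertices lie outside long segments.

We will pin those vertices and build a collection of labelled paths, using every non-central label and every non-small colour. At the end, the paths are placed inside the long segments.

### 7.1 Modifying a rainbow path

Write $a_i=i$ and $b_i=n-i$. The path
$$Q=b_1a_1b_0a_0\;b_3a_3b_2a_2\;\cdots\;b_{m-1}a_{m-1}b_{m-2}a_{m-2}\;b_{m+1}$$
has indices $2,1,0,3,6,5,4,7,\dots$. It uses every non-central label and non-small colour once, and only its last label is central. Its $j$th vertex and edge have radius $(n-j)/2+O(1)$.

Without changing its ends, labels or colours, the subpath $b_1a_1b_0a_0b_3a_3b_2a_2$ can be replaced by either of the following:

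- the path $b_1a_0b_0a_2$ and the cycle $a_1b_2a_3b_3$;
- the path $b_1a_3b_3a_2$ and the cycle $b_2a_1b_0a_0$.

The same holds after adding an even number to all subscripts. So, away from the ends of $Q$, we can detach a $4$-cycle through any given label or colour. We use three operations.

- To *cut* $Q$, delete an edge.
- To *open* $Q$, detach a $4$-cycle and delete one of its edges. This frees a colour and gives a four-vertex path with one end on each side of $n/2$. We may prescribe the colour or one end.
- To *vacate* a label, detach a $4$-cycle through it and delete that vertex. This frees the label and two colours, and leaves a three-vertex path.

Each operation takes place at a *site*. Sites will differ in radius by at least $100$ from one another and from the ends of $Q$, apart from the pairs of cuts in Section 7.3.

A *stub* is a non-central path end which still awaits an edge. A *demand* is a freed colour paired with a stub at its site. Other stubs are *spare*. Newly created paths that are not parts of $Q$ are *helper paths*.

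Whenever a new edge needs a non-small colour which has not been freed, we obtain it by opening $Q$. This creates a helper path with two spare stubs. To *attach* a stub is to join it to a new vertex with a central label.

**Choosing parameters.** Each step below consists of $O(1)$ operations and depends on one or two integer parameters, ranging over intervals of some length $W$. The new radii, central labels and small colours have the form $|f|+O(1)$. Here $f$ belongs to a bounded list of non-constant affine functions of the parameters, with coefficients in $\frac12\mathbb Z$. Each forbidden value therefore excludes a fraction $O(1/W)$ of the choices. So does a clash between two new sites, unless the sum or difference of their functions is a bounded constant, which will not occur.

Thus a step is possible if $o(W)$ values are forbidden in the relevant ranges. Until the cascades in Section 7.5, only $o(N_0)$ values are forbidden altogether, so $W=\Omega(N_0)$ always suffices.

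### 7.2 Moving demands to the centre

A *ray* is a demand of radius $r_1$ together with an *outer* stub of radius $r_0>r_1$. Its *ratio* is $r_0/r_1$.

To *advance* a ray, give the outer stub an edge of the freed colour, directed towards $n/2$. The edge lands at radius $|2r_1-r_0|$. If that label is central, the ray ends, and the stub of its demand is left over. Otherwise open $Q$ with that label as an end. The other end and the freed colour form the new demand, and the stub of the old demand becomes the outer stub.

We only advance rays of ratio $q<7/3$. Up to $O(1/N_0)$ errors in $q$, the next ratio is $1/|2-q|$. For $q<2$ this decreases $1/(q-1)$ by one, and for $2\le q<7/3$ the next ratio is at least $3$. So a ray with ratio bounded away from $1$ ends, or reaches ratio at least $7/3$, after $O(1)$ advances. Its $j$th landing has radius
$$|(j+1)r_1-jr_0|+O(1).\tag{7.1}$$

**Claim 7.1.** *While $o(N_0)$ values are forbidden, $O(\log\Lambda)$ operations suffice for either of the following.*

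1. *To end a ray of ratio at least $7/3$, leaving only spare stubs.*
2. *To eliminate a spare stub, leaving no new stubs or demands.*

*Proof.* All attachments here are to labels of radius at most $N_0/1000$.

For the first part, attach the outer stub. The edge has a non-small colour, so we obtain two stubs of radius $r_0/2\pm N_0/1000$. Use one as the outer stub, giving ratio at least $1.1$. Advance until the ray ends or has ratio at least $7/3$. By (7.1), this is a one-parameter step. It reduces the outer radius by a constant factor, and we repeat it.

For the second part, keep at most two stubs, with radii within $N_0/100$ of each other. Attach them in turn. If this creates two helper paths, join their left ends, choosing the second attachment so that this edge has an unused small colour. At most two stubs remain, with close radii which have roughly halved. Eventually all attaching edges have small colours. ∎

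### 7.3 Placing the branch vertices

**Choosing spines.** This paragraph and the next two apply only when $\ell\to\infty$. Put $K=10^5$, and let $K'$ be a large constant chosen below.

There is a path $P_0$ of order $o(n)$, with $O(1)$ branch vertices including its ends, which continues at one end into a segment of order at least $\Lambda/4$, its *tail*, and has at least $2K'$ other legs. Indeed, take a $5K'$-spine of order $O(\Lambda)$. If it contains a segment of order at least $\Lambda/4$, use the side of that segment with more legs. Otherwise walk to the spine from the nearest such segment, and continue along the side with more legs. Stop as soon as there are $2K'$ legs.

Hang $T$ from an end of $P_0$ and take disjoint $4K$-spines with $\Omega_K(\ell)$ legs. Discard the $O(1)$ spines meeting $P_0$; all but $O(1)$ of their legs are legs of $P_0$. Call a leg *pendant* if it leads down to a subtree containing no spine, and is not the edge to the tail. Make $K'$ legs of $P_0$ pendant by discarding the spines below the $K'$ least costly ones. This loses at most half of the legs. If $q$ spines remain, at most $2q+1$ legs are not pendant. Discard the spines for which fewer than half of the legs are pendant.

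Every spine now has at least $K$ pendant legs. Including those of $P_0$, there are at least $c_1\ell$ pendant legs, where $c_1\in(0,1)$ depends only on $K$. Put $M=1000\Lambda/c_1$, and choose $K'$ large in terms of $K$ and $c_1$. If there are more than $\lceil n/(100M)\rceil$ spines, keep only that many. At least $1000n/M$ pendant legs remain.

When $\ell$ is constant, let $P_0$ be empty, take no spines, and let the tail be any segment of order at least $\Lambda/4$. The first vertex of $Q$ is then a spare stub.

In both cases choose a sufficiently small constant $c>0$, and then a sufficiently large constant $R$.

**Junctions.** Identify $P_0$ with the beginning of $Q$, with the end next to the tail last. The *time* of radius $r$ is $(n-|P_0|)/2-r$. All sites will have positive time.

To each long segment outside $P_0$, of order $s$, assign the length $s-\lceil\Lambda^{0.1}(1+s\Lambda^{-0.9})\rceil$. These lengths sum to $n-|P_0|-o(N_0)$. Cut the rest of $Q$ into *stretches* of these lengths, taking the tail first and the others in non-increasing order, until $Q$ runs out. Do not cut between $P_0$ and the first stretch, or within $1000$ edges of the end of $Q$. The cuts are *junctions*. Each gives one demand and one spare stub.

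The first junction has time at least $\Lambda/9$. After a junction of radius $r$, the remaining lengths sum to at least $r$. Hence the preceding junction is at least $r/(5\ell)$ earlier. Consequently there are $O(t/\Lambda)$ junctions up to time $t$. Moreover, if time $t$ has radius $r$ and
$$t'=t-c\min(t,r),\tag{7.2}$$
then $(t',t]$ contains at most $1+5c\ell\min(t,r)/r=1+O(ct/\Lambda)$ junctions.

**Bodies.** Deleting its long segments splits each spine into at most $4K$ *bodies*, each of order $O(\Lambda^{0.25})$. Order the spines by the depth of their top vertices. Identify the bodies of spine $j$ with subpaths of $Q$ at times in $[jM,(1+c)jM]$, and cut $Q$ on both sides of each. Keep all bodies at least $\Lambda^{0.9}$ apart, and allow no other site in or next to a body.

Each body gives two demands, whose stubs are the adjacent ends of $Q$. Each spine edge from a body to a deleted segment gives a spare stub on that body. Thus a spine has two more demands than spare stubs.

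After each spine, tidy at central labels, treating the whole spine as pinned. The added vertices are ancestors of tops already treated. So they avoid later spines, and the only possible pinned neighbour of a new spine is the parent of its top. If that parent is non-central, put the top on the same side of $n/2$.

All bodies have time at most $n/50$, so all openings needed for these edges have time at least $n/5$. The positions of the bodies can be chosen: the parameter range has length $cjM$, earlier spines forbid $O(j\Lambda^{0.9})$ values, and junctions forbid a vanishing proportion.

**Flights.** When $\ell\to\infty$, put $f(\tau)=\lceil100K+100\tau/M\rceil$. For each $\tau=1.2^j\Lambda/1000\le n/5$, $j\ge0$, take $f(\tau)$ unused pendant legs whose pinned ends have time at most $\tau/10$. Give each a colour with time in $[\tau,1.01\tau]$, obtained by opening $Q$. Pin its other end at the corresponding label on the opposite side, vacating that label. We call this a *flight*. It creates two spare stubs at the time of its colour, and two demands at a time in $[1.9\tau,0.41n]$.

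There are enough legs. Up to a given $\tau$ we need at most $K'/2+700\tau/M$. The path $P_0$ supplies $K'$ and each of the first $\lfloor\tau/(20M)\rfloor$ spines supplies $K$. If there are fewer spines than that, all pendant legs are eligible. There are also enough parameter values, since only $o(\tau)$ are forbidden.

Pin the ends of $f(n)$ further pendant legs at central labels. These *final flights* each give two spare stubs at time at most $0.27n$. Set aside one stub from each. Some pendant leg remains unused, so some leaf is still free.

**The remaining vertices.** In both cases, now greedily pin at central labels all remaining vertices outside long segments. Also pin each vertex of a long segment that is joined to a pinned non-central vertex, except by a spine edge or the edge from $P_0$ to the tail. The pinned set was tidy, so, proceeding downwards, each vertex has at most two pinned neighbours. We arrange that (1.1) holds with $d=2$. This creates $O(\ell)$ sites, all of time at least $n/5$.

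### 7.4 Meeting the demands

Treat the demands in order of time. For a demand at time $t$, take a spare stub from Section 7.3 of time at most $t'$, as defined in (7.2). Open $Q$ at a time in $t-[0.6,0.7](t-t')$ and at a time in $t-[0.3,0.4](t-t')$. Each opening gives a demand and a spare stub. Pair each of the three spare stubs with the next demand in time. This gives three rays.

- If $t\le n/R^2$, advance each ray $R$ or $R+1$ times, so that the stub of its last demand lies on one of the two new helper paths. The outer stubs are left over. The three *returning* demands have times in $[cRt/10,(R+3)t]$ and join the list.
- If $t>n/R^2$, the ratios are bounded away from $1$. Advance each ray until it ends or has ratio at least $7/3$. Then apply Claim 7.1(1) if needed.

The openings and these advances form a two-parameter step. By (7.1), the landings of the first ray depend only on the first parameter, those of the third only on the second, and those of the middle ray on both. Along each ray the coefficients grow in absolute value. So there are no forced clashes.

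There are $O(t/\Lambda)$ original demands up to time $t$, with a constant independent of $R$, and none before time $\Lambda/800$. Hence there are $O(t/(cR\Lambda))$ returning demands up to time $t$. In the first case above, only $o(t)$ values are therefore forbidden in the relevant range. In the second, the parameter ranges have length $\Omega(N_0)$. So every step is possible.

**Claim 7.2.** *A suitable spare stub always exists.*

*Proof.* It suffices to show that the spare stubs of time at most $t'$ are at least as many as the demands of time at most $t$.

If $\ell$ is constant, then by the choice of $c$ and $R$ there are no returning demands and $(t',t]$ contains only one junction. The first vertex of $Q$ makes up for it.

Let $\ell\to\infty$. At most $1+3ct/M$ spines have their time interval meeting $(t',t]$. So spines, junctions and returning demands cause a shortfall of at most
$$\frac{2t}M+8K\Bigl(1+\frac{3ct}M\Bigr)+1+O\Bigl(\frac{ct}\Lambda\Bigr)+O\Bigl(\frac t{cR\Lambda}\Bigr)\le10K+\frac{4t}M.$$
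A flight whose demands have time at most $t$ has both its spare stubs before $t'$, so it causes no shortfall. If $t\le0.3n$, the largest $\tau\le t/1.1$ used for flights satisfies $t<1.9\tau$. Its $f(\tau)\ge100K+50t/M$ flights have contributed stubs but no demands. If $t>0.3n$, the final flights contribute $f(n)$ stubs. ∎

All demands have now been met with $O(\ell\log\Lambda)$ operations. We have $\Omega(\ell)$ spare stubs of radius $\Omega(n)$. If $\ell\to\infty$, these are the stubs set aside. If $\ell$ is constant and there are no junctions, take the first vertex of $Q$. Otherwise the first ray leaves such a stub, either on ending or at its first attachment, since it makes only $O(1)$ advances before then.

### 7.5 Preparing the centre

Choose constants $\alpha\ll\zeta\ll1$. Put
$$\varepsilon=4\zeta\alpha,\qquad g=\lfloor\varepsilon^2N_0\rfloor,\qquad N=N_0-g,\qquad w=\lfloor\varepsilon g\rfloor.$$
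Choose $i$ with $2^i=\Theta(\Lambda^{0.1})$.

**Seeds.** Attaching a stub of large radius gives two stubs of about half the radius. Repeating this, we obtain $\Theta(\ell\Lambda^{0.35})$ stubs of radius $\Theta(\ell\Lambda^{0.65})$. We can now create $O(\ell\Lambda^{0.3})$ spare stubs, called *seeds*, in any prescribed intervals of length $\Omega(N_0)$ at radii between $N_0$ and $O(2^iN_0)$. For each, open $Q$ in its interval, pair the demand with one of the stubs just obtained, and apply Claim 7.1(1).

Create all the seeds required below, and eliminate every other stub by Claim 7.1(2). The number of operations so far is $O(\ell\Lambda^{0.35}\log^2\Lambda)=o(N_0)$, as promised.

A *cascade* with parameters $(y,z,u)$ starts from a seed of radius within $u/2$ of $z_i$, where $z_j=y+2^j(z-y)$. In each of $i$ rounds, attach all current stubs to labels on the opposite side with radius within $u/2$ of $y$. A stub near $z_j$ gives two near $z_{j-1}$. We end with $2^i$ stubs of radius within $u/2+O(1)$ of $z$.

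**Using the colours in $(N,N_0]$.** Run $\lceil10g/2^i\rceil$ cascades with parameters $(N_0/100,\,3N_0/4,\,N_0/100)$. In this part, keep the new sites $10^5$ apart from one another, and likewise the new central labels. This is possible because $g/N_0$ is small.

For each unused colour in $(N,N_0]$, give one of the final stubs an edge of that colour, landing at radius about $N_0/4$. At least $9g$ stubs are available. At most $g+o(N)$ labels have been used in the landing region, and each excludes at most three stubs. Attach the remaining stubs to labels of radius at most $N_0/100$, using small colours.

**Creating links.** Divide $[0,N_0/2]$ into a bounded number of equal intervals of length $u\le\varepsilon w/100$. For the interval with midpoint $y$, run $\lfloor4\alpha u/2^i\rfloor$ cascades with $z=N_0/2+\zeta(N_0-y)$, modified as follows.

In a round which starts with $2q\ge100$ helper paths, number them by radius and arrange them in the order $1,q+1,2,q+2,\dots$. Join consecutive paths, alternately at their left and right ends, by attaching the two stubs to one common central vertex. These two stubs are far enough apart that their new sites do not clash. Attach the two unpaired stubs separately.

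The central labels can be chosen greedily. As a function of $y$, each $z_j$ has slope of absolute value at least $\zeta$. The cascades for a given $y$ create $O(\alpha u2^{-j})$ sites near $z_j$. So any interval of length $u$ contains $O(\alpha u/\zeta)$ of these sites, and at most $u/10^5+o(N)$ earlier ones. Together with the used labels, they exclude fewer than half of the $u+O(1)$ choices.

Each cascade uses $2^{i-2}+O(i)$ central labels on each side. Let $Y$ be the set of these labels. It has $(\alpha+o(1))u$ elements in each of our intervals on each side, so it satisfies the first part of (A2) with $h=\alpha$.

Finally, arrange the last $2^{i-1}$ helper paths of each cascade in a row. Join consecutive ones, alternately at their left and right ends, through an *unlabelled* vertex, which will be a link. Choose the row greedily so that no difference between joined ends occurs more than $\lceil2^{i/2}\rceil$ times. This is possible until $O(2^{i/2})$ paths remain. Attach all remaining stubs using small colours. We obtain $(\alpha+o(1))N_0$ links, and each difference occurs $o(N)$ times.

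### 7.6 Placing the paths in the tree

No stubs or demands remain. Every non-central label and non-small colour is used exactly once, and no cycle has been created. A path end is advanced in at most two of the steps of Section 7.4 and in one application of Claim 7.1(1). So it has grown by $O(\log\Lambda)$ vertices.

Place each path grown from a body at the corresponding end of its long segment. The first piece of the first stretch follows $P_0$ in the tail. A stretch belonging to a segment of order $s$ has been cut into at most $2+s\Lambda^{-0.9}$ pieces. By the margin in its length, these pieces and their extensions fit into that segment, with at least two free vertices between consecutive pinned parts.

At least $N_0-o(N_0)$ vertices of long segments remain, forming $O(\ell)$ paths. The helper paths, including links, have order $O(\Lambda^{0.1})$ each and $O(\alpha N)$ in total. Place them greedily, again leaving gaps of at least two free vertices. This gives a tidy $2$-consistent partial embedding in which all free vertices have degree two.

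Translate the labels by $-m$, so that the central labels become $[0,N+g]$. We check that the full instance is $(1/20,\alpha/2,\varepsilon)$-admissible.

- Outside $Y$, the used central labels are $o(N)$ arbitrary ones and $O(g)$ in $[0.2N,0.8N]$. The same is true of the used colours in $[N]$. These sets have norm $O(g/N)+o(1)\le\varepsilon$, which gives (A1).
- The neighbours of a link are on the same side, within $u$ of a base at distance at most $2\zeta N$ from $[0,N]$. The preceding estimate also gives the norm condition in (A3), so links are good. Their depths sum to at most $\varepsilon N^2$.
- The other roots are declared bad. There are $O(g)+o(N)$ of them, and their pinned neighbours are central. This completes (A3).
- There are at most $2\alpha N\le\sqrt\varepsilon N/\log(N/w)$ roots, since $\alpha\ll\zeta$. This completes (A2).
- There are at least $\alpha N/2$ links. At least $N/2$ other free vertices lie in $O(g)+o(N)$ bare paths, which gives the sockets in (A4).

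By Lemma 5.2, the trees in our sequence are eventually graceful. This contradiction proves Lemma 1.7. ∎
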